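\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^N}
\newcommand{\ir}{\int_{\mathbb R^N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\begin{document}

\title{Finite time blow-up below the mountain pass level for mass supercritical Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
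\maketitle

\begin{abstract}
We study the equation
\[
i\psi_t+\Delta\psi+V(x)\psi+|\psi|^{p-2}\psi=0,\qquad \psi(t)\in H^1(\rn),
\]
for $2+\frac4N<p\le 2+\frac4{N-1}$. This range contains the cubic equation in $\R^3$ and all mass supercritical powers on the line. We prove that a solution whose Pohozaev functional stays below a negative constant blows up in finite time. Neither finite variance nor symmetry is assumed. Under a smallness condition on $V$, it follows that every solution with energy below the mountain pass level is either global and bounded or blows up in finite time, according to the side of the mountain on which it starts. For $V\equiv0$, every solution with negative energy blows up in finite time, and we obtain the strong conjecture of Holmer and Roudenko for the cubic equation in $\R^3$. We also show, at every energy and for every bounded potential, that the kinetic energy of a global solution is bounded on average. The proofs rest on a virial inequality with a bounded vector field which is constructed from the solution.
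\end{abstract}

\section{Introduction}

This paper deals with the Cauchy problem
\[
\left\{
\begin{array}{l}
i\psi_t+\Delta\psi+V(x)\psi+|\psi|^{p-2}\psi=0\smallskip\\
\psi(0)=\psi_0\in S_\rho,
\end{array}
\right.
\eqno{(C_\rho)}
\]
where $N\ge1$, $\rho>0$ and $S_\rho=\{u\in H^1(\rn,\mathbb C):\|u\|_2=\rho\}$. Our standing assumption on the exponent is
\begin{equation}\label{p}
2+\frac4N<p\le2+\frac4{N-1}\qquad(6<p<\infty\ \text{ if }N=1),
\end{equation}
and we write $\gamma=\frac N2(p-2)>2$. The potential is real valued and satisfies
\begin{equation}\label{V}
V\in L^r+L^\infty,\qquad \min\{1,|x|\}\,V\in L^s+L^\infty,
\end{equation}
for some finite $r,s$ with $r\ge2$, $r>\frac N2$ and $s>2$, $s\ge N$. Problem $(C_\rho)$ has a unique $H^1$ solution on a maximal interval $(T_-,T_+)$, which conserves the mass and the energy
\[
F(u)=\frac12\ir(|\nabla u|^2-V(x)|u|^2)\,dx-\frac1p\ir|u|^p\,dx .
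\]
If $T_+$ or $T_-$ is finite, then $\|\nabla\psi(t)\|_2\to\infty$ at that time.

The critical points of $F$ on $S_\rho$, or normalized solutions, are the profiles of the standing waves of $(C_\rho)$. Since $p>2+\frac4N$, the energy has no lower bound on $S_\rho$. For $V\equiv0$ the positive normalized solution $Z_\rho$ is a mountain pass point, as shown by Jeanjean \cite{Je}; we denote its energy by $m_\rho$. Molle, Riey and Verzini \cite{MRV} proved that a mountain pass solution persists for attractive potentials, under explicit bounds on $V$ and on
\[
W(x)=|x|V(x),
\]
and that it may be accompanied by a local minimizer. Other classes of potentials are treated in \cite{BMRV,BQZ,CJ,DZ}. The weight $|x|$ enters \cite{MRV} through the Pohozaev functional
\[
P(u)=\|\nabla u\|_2^2-\frac\gamma p\|u\|_p^p-\frac12\ir V(x)\big(N|u|^2+2\re(\bar u\,x\cdot\nabla u)\big)\,dx .
\]

The mountain pass geometry suggests a simple picture of the dynamics. A solution with energy below the pass cannot cross the mountain. On one side it should remain bounded, and on the other side, where $P<0$, it should collapse. The classical proof of collapse uses the virial identity
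\[
\frac{d^2}{dt^2}\ir|x|^2|\psi|^2\,dx=8P(\psi),
\]
and therefore needs $|x|\psi_0\in L^2$; see \cite{Gl,BC,HR1}. Whether finite time blow-up holds in the energy space itself is a long-standing question, already for $V\equiv0$ and negative energy.

Ogawa and Tsutsumi answered it for radial data with $N\ge2$ and $p\le6$ \cite{OT1}, and for the mass critical equation on the line \cite{OT2}. Martel \cite{Ma} combined partial symmetry with partial decay. For the mass critical equation near the ground state, see Merle and Rapha\"el \cite{MR}. For general supercritical data, the results of Glangetas and Merle \cite{GM}, Holmer and Roudenko \cite{HR2}, Akahori and Nawa \cite{AN}, and Du, Wu and Zhang \cite{DWZ} give an alternative: either $T_+<\infty$, or $\|\nabla\psi(t_n)\|_2\to\infty$ along a sequence $t_n\to\infty$. For the cubic equation in $\R^3$, Holmer and Roudenko \cite{HR2} conjectured that the first case always occurs. To our knowledge, the second case has not been excluded so far.

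In this paper we exclude it in the range \eqref{p}. To state the result, we define the mountain pass level
\[
m_{V,\rho}=\inf_{\xi\in\Gamma}\sup_{h>0}F(\xi(h)),
\]
where $\Gamma$ consists of the continuous paths $\xi:(0,\infty)\to S_\rho$ such that $\|\nabla\xi(h)\|_2\to0$ as $h\to0$ and $F(\xi(h))\to-\infty$ as $h\to\infty$. The far side of the mountain is
\[
\cB=\Big\{u\in S_\rho:\ F(u)<m_{V,\rho},\ P(u)<0,\ \|\nabla u\|_2>\tfrac12\|\nabla Z_\rho\|_2\Big\}.
\]

\begin{teo}\label{T1}
Let \eqref{p} and \eqref{V} hold, with $W\in L^s(\rn)$. There exists $\eta=\eta(N,p)>0$ with the following property. Assume that the distributions $V_k=(x\cdot\nabla)^kV$, $k=0,1,2$, are functions satisfying
\begin{equation}\label{small}
\ir|V_k|\,|u|^2\,dx\le\eta\big(\|\nabla u\|_2^2+\|\nabla Z_\rho\|_2^2\big)\qquad\text{for all }u\in S_\rho,
\end{equation}
and let $F(\psi_0)<m_{V,\rho}$.
\begin{enumerate}
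\item If $\psi_0\in\cB$, then the solution of $(C_\rho)$ blows up in finite time in both time directions. Moreover, $T_+-T_-$ is bounded by a constant depending only on $N,p,V,\rho$ and $m_{V,\rho}-F(\psi_0)$.
\item If $\psi_0\notin\cB$, then the solution is global and bounded in $H^1(\rn)$.
\end{enumerate}
\end{teo}

\begin{cor}\label{C1}
Let \eqref{p} hold and $V\equiv0$. If $\psi_0\in S_\rho$ satisfies
\[
F(\psi_0)<m_\rho\qquad\text{and}\qquad\|\nabla\psi_0\|_2>\|\nabla Z_\rho\|_2,
\]
then $T_-$ and $T_+$ are finite. In particular, this holds whenever $F(\psi_0)\le0$.
\end{cor}

These results come from the following substitute for the virial identity, which needs no smallness and no regularity of $V$.

\begin{teo}\label{T2}
Let \eqref{p} and \eqref{V} hold, with $W\in L^s(\rn)$. For every $\eps>0$ there exists $C=C(N,p,V,\rho,\eps)$ such that every solution of $(C_\rho)$ satisfies
\begin{equation}\label{main}
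\int\phi^2\Big[P(\psi)+\eps\big(1+\|\nabla\psi\|_2^2\big)\Big]dt\ge-C\int(\phi')^2\,dt
\qquad\text{for all }\phi\in C^1_c(T_-,T_+).
\end{equation}
Consequently, if $F(\psi_0)\le E$ and $P(\psi(t))\le-\delta<0$ on an interval $I\subset(T_-,T_+)$, then the length of $I$ is bounded by a constant depending only on $N,p,V,\rho,E,\delta$.
\end{teo}

Our last result requires no decay of $V$ and no bound on the energy.

\begin{teo}\label{T3}
Let \eqref{p} and \eqref{V} hold.
\begin{enumerate}
\item There exists $C=C(N,p,V,\rho)$ such that every solution of $(C_\rho)$ with $T_+=\infty$ satisfies
\[
F(\psi_0)\ge-C,\qquad\sup_{t\ge1}\int_t^{t+1}\|\nabla\psi(t')\|_2^2\,dt'\le C\big(1+|F(\psi_0)|\big).
\]
In particular, no solution satisfies $\|\nabla\psi(t)\|_2\to\infty$ as $t\to\infty$.
\item Assume that $V\in L^\infty(\rn)$ and $\alpha:=\frac4{p-2}-(N-1)>0$. If $T_+<\infty$, then for $t$ close to $T_+$
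\[
\int_t^{T_+}(T_+-t')\|\nabla\psi(t')\|_2^2\,dt'\le C(\psi_0)\,(T_+-t)^{\frac{2\alpha}{1+\alpha}} .
\]
\end{enumerate}
\end{teo}

\begin{rem}
For $N=3$ and $p=4$, Corollary \ref{C1} is the strong conjecture of \cite{HR2}. When $V\equiv0$, the solutions with $F(\psi_0)<m_\rho$ and $\|\nabla\psi_0\|_2<\|\nabla Z_\rho\|_2$ scatter \cite{DHR,FXC,AN}. Hence, in the range \eqref{p}, every $H^1$ solution below $m_\rho$ either scatters or blows up in finite time.
\end{rem}

\begin{rem}
Condition \eqref{small} covers two regimes analogous to those of \cite{MRV}. It holds for every $\rho$ if $N\ge3$ and the norms $\|V_k\|_{N/2}$ are small. It holds for small $\rho$ if $V_k\in L^r+L^\infty$, because $\|\nabla Z_\rho\|_2/\rho\to\infty$ as $\rho\to0$; thus every $V\in C^2_c(\rn)$ is allowed, whatever its sign and depth. Conditions on the radial derivatives of $V$ are used in a similar way in \cite{DZ}. The level $m_{V,\rho}$ is sharp, see Remark \ref{sharp}.
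\end{rem}

\begin{rem}
Let $N\ge3$, $V\ge0$ and $2\|W\|_N\le(\gamma-2)S^{1/2}$, where $S$ is the Sobolev constant. Since $p\le4$, we have
\begin{align*}
F(u)-\frac1\gamma P(u)={}&\frac{\gamma-2}{2\gamma}\|\nabla u\|_2^2+\frac{4-p}{2(p-2)}\ir V|u|^2\,dx\\
&+\frac1\gamma\ir V\re(\bar u\,x\cdot\nabla u)\,dx\ \ge\ 0 .
\end{align*}
This is the computation by which standing waves of negative energy are excluded in \cite{MRV}. By Theorem \ref{T2} with $s=N$, under the same condition and \eqref{V} every solution of negative energy blows up in finite time.
\end{rem}

\begin{rem}
For radial solutions and $V\equiv0$, an estimate like the one in Theorem \ref{T3}(2) is due to Merle, Rapha\"el and Szeftel \cite{MRS}. For $N=2$ our exponent coincides with theirs, so it is attained by their collapsing ring solutions.
\end{rem}

\begin{rem}
The upper bound in \eqref{p} says that the equation is at most mass critical on hyperplanes. It is needed in Lemma \ref{hyper}. For $N\ge2$ we leave open the remaining Sobolev subcritical exponents, as well as the mass critical one.
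\end{rem}

Let us describe the idea. A fixed bounded vector field cannot act as a dilation at every place where the solution may concentrate, so we let the field depend on $\psi(t)$. Its $k$-th component is built from the marginal of $|\psi(t)|^2$ on the $k$-th axis. It has slope $1$ where this marginal exceeds a given level, and slope between $0$ and $1$ elsewhere. It is bounded because the mass is finite. The time derivative of the field produces a new term in the virial identity. We define the field through a convex envelope, which gives this term the right sign. The term with higher derivatives of the field is then made small by averaging over the level.

Several ingredients have precedents. Weights depending on the solution appear in the interaction Morawetz estimates \cite{CKSTT}; at low density our field is a multiple of the one used by Planchon and Vega \cite{PV}. The convex envelope is the one that describes sticky particles \cite{BG}, and the field plays a role similar to Graf's vector field in many-body scattering \cite{Gr}. Logarithmic averaging of virial weights is used by Dodson and Murphy \cite{DM}. The fact that a bounded field suffices for finite time blow-up is exploited in \cite{OT1,BHL}.

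Section 2 collects notation and standard facts. The vector fields are constructed in Section 3. Theorems \ref{T2} and \ref{T3} are proved in Section 4, and Theorem \ref{T1} and its corollary in Section 5.

\section{Notation and preliminary results}

We write $\|\cdot\|_q$ for the norm of $L^q$, and $K(u)=\|\nabla u\|_2^2$. The letter $C_0$ denotes absolute constants. Other constants are denoted by $C$; all of them may change from line to line.

A function in $L^q$, $q<\infty$, is the sum of a bounded function and a function with small $L^q$ norm. Hence \eqref{V} and the Sobolev inequality give, for every $\eps>0$,
\begin{equation}\label{form}
\ir|V||u|^2\,dx+\big\|\min\{1,|x|\}Vu\big\|_2^2\le\eps K(u)+C_\eps\|u\|_2^2 .
\end{equation}
If $W\in L^s$, the same bound holds for $\|Wu\|_2^2$.

We use the following facts from \cite[Theorems 4.3.1 and 5.3.1]{Caz}. Problem $(C_\rho)$ is locally well posed in $H^1$, with the conservation laws and the blow-up alternative stated above. If initial data converge in $H^1$, the solutions converge in $C(J;H^1)$ for every compact subinterval $J$ of the existence interval of the limit. If $\psi_0\in H^2$, then $\psi\in C((T_-,T_+);H^2)\cap C^1((T_-,T_+);L^2)$.

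For $M>0$ we set
\[
\cD_M=\{n=f^2:\ f\in H^1(\R),\ f\ge0,\ \|f\|_2^2=M\},
\]
and for $n\in\cD_M$ we define
\[
m[n](y)=\frac12\int_\R\sgn(y-z)\,n(z)\,dz .
\]
Thus $m[n]'=n$ and $m[n](\pm\infty)=\pm M/2$. For $u\in S_\rho$ and $1\le k\le N$, we denote by
\[
n_k(y)=f_k^2(y)=\int_{\{x_k=y\}}|u|^2,\qquad j_k(y)=\int_{\{x_k=y\}}\im(\bar u\,\partial_ku)
\]
the marginals of the mass and of the momentum. When $N=1$, these integrals are point values. Then $j_k\in L^1(\R)$, $n_k\in\cD_{\rho^2}$ and
\begin{equation}\label{marg}
\|f_k'\|_2\le\|\partial_ku\|_2,\qquad\|n_k\|_\infty\le\|u\|_{H^1}^2 .
\end{equation}

\begin{lemma}\label{hyper}
Let $\beta=\frac{N-1}2(p-2)\in[0,2]$. For $u\in S_\rho$ and $L>0$,
\[
\int_{\{x:\ n_k(x_k)<L\}}|u|^p\,dx\le C(N,p)\,L^{\frac{p-2}2}\rho^{2-\beta}K(u)^{\frac\beta2}.
\]
\end{lemma}

\begin{proof}
Let $e_k(y)=\int_{\{x_k=y\}}|\nabla u|^2$. For almost every $y$ with $n_k(y)<L$, the Gagliardo--Nirenberg inequality in $\R^{N-1}$ gives
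\[
\int_{\{x_k=y\}}|u|^p\le C\,n_k^{\frac{p-\beta}2}e_k^{\frac\beta2}\le C\,L^{\frac{p-2}2}\,n_k^{1-\frac\beta2}e_k^{\frac\beta2}.
\]
For $N=1$ this is trivial, with $\beta=0$. We integrate in $y$ and use H\"older's inequality.
\end{proof}

We call a vector field $\bX(x)=(X_1(x_1),\dots,X_N(x_N))$ \emph{admissible} if
\[
[\bX]:=\sum_k\big(\|X_k\|_{W^{1,\infty}}+\|X_k''\|_2\big)<\infty,
\]
and if either $\bX(0)=0$ or $V\in L^\infty$. For such a field we set
\begin{align*}
\cM(\bX,u)={}&\im\ir\bar u\,\bX\cdot\nabla u\,dx=\sum_k\int_\R X_k\,j_k\,dy,\\
\Pi(\bX,u)={}&\ir V\big(\dv\bX\,|u|^2+2\re(\bar u\,\bX\cdot\nabla u)\big)\,dx,\\
G(\bX,u)={}&\sum_k\ir\big(2X_k'|\partial_ku|^2+X_k''\re(\bar u\,\partial_ku)\big)\,dx\\
&-\frac{p-2}p\ir\dv\bX\,|u|^p\,dx-\Pi(\bX,u).
\end{align*}
For the unbounded field $\bX=x$, and $W\in L^s$, the last formula gives $G(x,u)=2P(u)$. By \eqref{form} and \eqref{marg}, the map $G(\bX,\cdot)$ is Lipschitz on bounded subsets of $H^1$, uniformly for $[\bX]$ bounded.

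\begin{lemma}\label{fixed}
Let $\psi$ solve $(C_\rho)$, and let $T_-<t_1<t_2<T_+$. For every admissible, time independent $\bX$,
\begin{equation}\label{vir}
\cM(\bX,\psi(t_2))-\cM(\bX,\psi(t_1))=\int_{t_1}^{t_2}G(\bX,\psi(t))\,dt .
\end{equation}
Moreover, the marginals of $\psi(t)$ satisfy
\begin{equation}\label{cont}
m[n_k(t_2)]-m[n_k(t_1)]=-2\int_{t_1}^{t_2}j_k(t)\,dt\qquad\text{in }L^1(\R).
\end{equation}
\end{lemma}

\begin{proof}
By continuous dependence we may assume $\psi_0\in H^2$. Then
\[
\frac d{dt}\cM(\bX,\psi)=-\re\ir\overline{\big(\Delta\psi+V\psi+|\psi|^{p-2}\psi\big)}\,\big(2\bX\cdot\nabla\psi+\dv\bX\,\psi\big)\,dx .
\]
The second factor belongs to $H^1$, because $X_k''\psi\in L^2$ by \eqref{marg}. Integration by parts gives \eqref{vir}.

Next, let $\theta\in C_c^\infty(\R)$ and $\Theta(z)=\frac12\int\sgn(y-z)\theta(y)\,dy$. Then $\Theta$ is bounded, $\Theta'=-\theta$, and
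\[
\frac d{dt}\int_\R\theta\,m[n_k]\,dy=\frac d{dt}\ir\Theta(x_k)|\psi|^2\,dx=-2\int_\R\theta j_k\,dy .
\]
This is \eqref{cont}.
\end{proof}

Finally, we recall the maximal theorem on the line. Let $\mu$ be a Radon measure on $\R$, and let
\[
\mathsf M_\mu q(y)=\sup_I\frac1{\mu(I)}\int_I|q|\,d\mu,
\]
where $I$ runs over the bounded open intervals with $y\in I$ and $\mu(I)>0$. Then
\begin{equation}\label{HL}
\|\mathsf M_\mu q\|_{L^2(\mu)}\le C_0\|q\|_{L^2(\mu)},
\end{equation}
with $C_0$ independent of $\mu$; see e.g.\ \cite{GK}. Indeed, every finite family of intervals has a subfamily with the same union and overlap at most two. This gives the weak type $(1,1)$ inequality with constant $2$, and \eqref{HL} follows by interpolation.

\section{Vector fields adapted to a density}

For $a,b>0$, let $h_{a,b}$ be the continuous probability density on $\R$ which vanishes outside $(-a,b)$ and is affine on $[-a,0]$ and on $[0,b]$. For a locally integrable function $g$ we set
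\[
g_{a,b}(y)=\int_\R g(y+z)\,h_{a,b}(z)\,dz,\qquad g^*(y)=\sup_{a,b>0}g_{a,b}(y).
\]

\begin{lemma}\label{max}
Let $n=f^2\in\cD_M$. Then $n^*\ge n$, $n^*>0$, $n^*\in H^1(\R)$, and
\[
\|(n^*)'\|_2\le C_0\|n'\|_2,\qquad\int_\R n\,\Big|\frac{(n^*)'}{n^*}\Big|^2dy\le C_0\|f'\|_2^2 .
\]
\end{lemma}

\begin{proof}
The function $n$ belongs to $H^1(\R)$, so it is bounded and uniformly continuous. Hence $n^*$ is continuous and $n^*\ge n$. Also $n^*>0$, since $n\not\equiv0$.

Each $h_{a,b}$ is a positive superposition of characteristic functions of open intervals containing $0$. Therefore $g^*$ is bounded by the Hardy--Littlewood maximal function of $g$, and $n^*$ and $|n'|^*$ belong to $L^2$.

We now follow Kinnunen \cite{Ki}. The function $n^*$ is the supremum of the countably many functions $n_{a,b}$ with $a,b$ rational. Each finite maximum of them belongs to $H^1$, and its derivative is bounded by $|n'|^*$. Passing to the weak limit, we find that $n^*\in H^1$ and
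\begin{equation}\label{kin}
|(n^*)'|\le|n'|^*\qquad\text{a.e.}
\end{equation}
This gives the first estimate.

For the second one, let $d\mu=n\,dy$, and let $q=2|f'|/f$ on $\{f>0\}$ and $q=0$ elsewhere. Then $|n'|=qn$ and $\|q\|_{L^2(\mu)}\le2\|f'\|_2$. For every bounded open interval $I$ containing $y$,
\[
\int_I|n'|\le\mathsf M_\mu q(y)\int_In .
\]
By superposition, $|n'|_{a,b}\le\mathsf M_\mu q\cdot n_{a,b}$. Hence \eqref{kin} yields $|(n^*)'|/n^*\le\mathsf M_\mu q$, and we conclude by \eqref{HL}.
\end{proof}

The next proposition is the core of the paper.

\begin{prop}\label{field}
Let $L>0$ and $\Lambda\ge1$. To every $n=f^2\in\cD_M$, $M>0$, one can associate a function $X=X[n]\in W^{1,\infty}(\R)$ with the following properties.
\begin{enumerate}
\item[(a)] $0\le X'\le1$, and $X'=1$ on $\{n^*\ge L\}\supset\{n\ge L\}$. If $n$ is even, then $X$ is odd.
\item[(b)] $\|X\|_\infty\le e^\Lambda L^{-1}M$ and $\|X''\|_2\le C_0e^\Lambda L^{-1}\|f\|_{H^1}^2$.
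\item[(c)] $\|fX''\|_2\le C_0\Lambda^{-1}\|f'\|_2$.
\item[(d)] If $n,\hat n\in\cD_M$ and $m[n]-m[\hat n]\in L^1(\R)$, then
\[
\int_\R\big(X[n]-X[\hat n]\big)\big(m[n]-m[\hat n]\big)\,dy\ge0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1. The field at a single level}

Fix $\ell>0$ and write $m=m[n]$. Let
\[
g(y)=\frac\ell2y^2-\int_0^ym(z)\,dz,\qquad\text{so that}\qquad g''=\ell-n\le\ell .
\]
The function $g$ is bounded from below, because $m$ is bounded. Its convex envelope is
\[
\check g(y)=\inf_{a,b>0}\frac{b\,g(y-a)+a\,g(y+b)}{a+b}.
\]
It is an infimum of functions whose second derivative is at most $\ell$. Hence $0\le\check g''\le\ell$ in the sense of distributions, and $\check g\in C^{1,1}$. By Taylor's formula,
\[
\frac{b\,g(y-a)+a\,g(y+b)}{a+b}-g(y)=\frac{ab}2\,(g'')_{a,b}(y).
\]
Therefore $w_\ell:=g-\check g$ satisfies
\begin{equation}\label{w}
w_\ell=\sup_{a,b>0}\frac{ab}2\,(n_{a,b}-\ell)\ge0,\qquad\{w_\ell>0\}=\{n^*>\ell\}.
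\end{equation}
By Lemma \ref{max}, $n^*$ vanishes at infinity. So $w_\ell$ has compact support and belongs to $W^{2,\infty}(\R)$. We define
\begin{equation}\label{Xl}
X_\ell=\frac{m+w_\ell'}\ell=y-\frac{\check g'}\ell .
\end{equation}
The envelope $\check g$ is affine on each component of $\{w_\ell>0\}$, and $w_\ell''=0$ a.e.\ on $\{w_\ell=0\}$. Thus, almost everywhere,
\begin{equation}\label{Xl'}
X_\ell'=1\ \text{ on }\{n^*>\ell\},\qquad X_\ell'=\frac n\ell\ \text{ on }\{n^*\le\ell\}.
\end{equation}
In particular, $0\le X_\ell'\le1$. Since $X_\ell=m/\ell$ outside a compact set, we also have $|X_\ell|\le M/(2\ell)$. If $n$ is even, then $X_\ell$ is odd.

\medskip
\emph{Step 2. Monotonicity}

Let $n,\hat n$ be as in (d), and mark with a hat the objects associated with $\hat n$. By \eqref{Xl}, we have $X_\ell-\hat X_\ell\in L^1\cap L^\infty$ and
\[
m-\hat m=\ell(X_\ell-\hat X_\ell)-(w_\ell-\hat w_\ell)' .
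\]
Integration by parts gives
\[
\int_\R(X_\ell-\hat X_\ell)(m-\hat m)=\ell\int_\R(X_\ell-\hat X_\ell)^2+\int_\R(X_\ell'-\hat X_\ell')(w_\ell-\hat w_\ell).
\]
By \eqref{w} and \eqref{Xl'}, $X_\ell'=1$ where $w_\ell>0$, and $\hat X_\ell'=1$ where $\hat w_\ell>0$. So the last integrand equals
\[
(1-\hat X_\ell')\,w_\ell+(1-X_\ell')\,\hat w_\ell\ge0 .
\]
Hence (d) holds for $X_\ell$.

\medskip
\emph{Step 3. Averaging over the level}

Let $L_0=e^{-\Lambda}L$. By \eqref{w} and \eqref{Xl}, $X_\ell(y)$ is jointly measurable in $(\ell,y)$, and we define
\[
X=\frac1\Lambda\int_{L_0}^LX_\ell\,\frac{d\ell}\ell .
\]
This is an average with respect to a probability measure. Thus (d), the bounds $0\le X'\le1$, the symmetry and the first bound in (b) follow from Steps 1 and 2.

Set $\nu=\min\{L,\max\{L_0,n^*\}\}$. Integrating \eqref{Xl'} in $\ell$, we obtain
\[
\Lambda X'=\log\frac\nu{L_0}+n\Big(\frac1\nu-\frac1L\Big).
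\]
In particular $X'=1$ on $\{n^*\ge L\}$, which completes the proof of (a). Moreover $X'\in H^1_{\rm loc}$, and
\[
\Lambda X''=\frac{\nu'}\nu\Big(1-\frac n\nu\Big)+n'\Big(\frac1\nu-\frac1L\Big).
\]
This vanishes a.e.\ on $\{n^*\ge L\}$. On $\{n^*<L\}$ we have $\nu\ge n^*\ge n$ and $|\nu'|\le|(n^*)'|$, so that
\[
\Lambda|X''|\le\frac{|(n^*)'|+|n'|}\nu .
\]
Since $\nu\ge L_0$ and $\|n'\|_2\le2\|f\|_{H^1}^2$, Lemma \ref{max} gives the second bound in (b). Finally, using $f|n'|=2n|f'|$, we get
\[
\Lambda f|X''|\le f\,\frac{|(n^*)'|}{n^*}+2|f'|\qquad\text{a.e.\ in }\R,
\]
and (c) follows from Lemma \ref{max}.
\end{proof}

Proposition \ref{field} suffices when $V\equiv0$. To recover the potential term in $P$, we need a field that coincides with $x$ on a large ball. We obtain it by reflection, after adding some mass near the origin.

\begin{prop}\label{pinned}
Let $M>0$, $0<L\le1$, $\Lambda\ge1$ and $R\ge1+M$. To every $n=f^2\in\cD_M$ one can associate a function $Y=Y[n]\in W^{1,\infty}(\R)$ with the following properties.
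\begin{enumerate}
\item[(a)] $0\le Y'\le1$, $Y'=1$ on $\{n\ge L\}$, and $Y(y)=y$ for $|y|\le R$.
\item[(b)] $\|Y\|_\infty\le C$ and $\|Y''\|_2\le C(1+\|f\|_{H^1}^2)$, where $C=C(M,L,\Lambda,R)$.
\item[(c)] $\|fY''\|_2\le C_0\Lambda^{-1}(1+\|f'\|_2)$.
\item[(d)] Property (d) of Proposition \ref{field} holds with $Y$ in place of $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix an even $\zeta\in C_c^\infty(-2,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Let $\chi(y)=\zeta^2(y/R)$, so that $\int\chi\ge2R$. We define
\[
n_+(y)=n(|y|)+c\,\chi(y),\qquad c=8L+\frac{2\int_{-\infty}^0n}{\int_\R\chi}\in[8L,9].
\]
The density $n_+$ is even, and its mass $M_+=2M+8L\int\chi$ does not depend on $n$. Its square root is the length of the vector $(f(|y|),\sqrt c\,\zeta(y/R))$. Hence $n_+\in\cD_{M_+}$ and
\begin{equation}\label{plus}
\|(\sqrt{n_+})'\|_2^2\le2\|f'\|_2^2+9\|\zeta'\|_2^2 .
\end{equation}
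We have $h_{4R,4R}\ge1/(16R)$ on $[-3R,3R]$, and $n_+\ge8L$ on $[-R,R]$. Therefore $n_+^*\ge L$ on $[-2R,2R]$. By Proposition \ref{field}(a), $X[n_+]$ is odd and
\begin{equation}\label{id}
X[n_+](y)=y\qquad\text{for }|y|\le2R .
\end{equation}
We set $Y[n]=X[n_+]$ on $[0,\infty)$, and $Y[n](y)=-Y[n(-\,\cdot\,)](-y)$ for $y<0$. Since $n_+\ge n$ on $[0,\infty)$, properties (a), (b) and (c) follow from Proposition \ref{field}, \eqref{plus} and \eqref{id}.

Let now $n,\hat n\in\cD_M$ with $m[n]-m[\hat n]\in L^1$. For $y\ge2R$,
\[
m[n_+](y)-m[\hat n_+](y)=\int_y^\infty(\hat n-n)=m[n](y)-m[\hat n](y).
\]
Using \eqref{id} and the symmetry, we obtain
\[
2\int_0^\infty(Y[n]-Y[\hat n])(m[n]-m[\hat n])=\int_\R(X[n_+]-X[\hat n_+])(m[n_+]-m[\hat n_+])\ge0 .
\]
The integral over $(-\infty,0)$ is treated in the same way.
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}

\subsection{The virial inequality with a moving field}

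For $u\in S_\rho$, with marginals $n_1,\dots,n_N$, we define
\[
\bX[u](x)=\big(X[n_k](x_k)\big)_{k=1}^N,\qquad\bY[u](x)=\big(Y[n_k](x_k)\big)_{k=1}^N .
\]
The parameters $L,\Lambda,R$ will be chosen independently of $u$. The field $\bY[u]$ is always admissible, and $\bX[u]$ is admissible if $V\in L^\infty$.

\begin{lemma}\label{Gest}
For every $u\in S_\rho$,
\begin{equation}\label{G}
\begin{split}
G(\bY[u],u)\le{}&2K(u)-\frac{2\gamma}p\|u\|_p^p-\Pi(\bY[u],u)\\
&+C\Lambda^{-1}\big(1+K(u)\big)+CL^{\frac{p-2}2}K(u)^{\frac\beta2},
\end{split}
\end{equation}
where $C=C(N,p,\rho)$. If $V\in L^\infty$, the same inequality holds for $\bX[u]$, for every $L>0$.
\end{lemma}

\begin{proof}
Write $Y_k=Y[n_k]$. Since $Y_k'\le1$, we have $2\sum_k\int Y_k'|\partial_ku|^2\le2K(u)$. By property (c) and \eqref{marg},
\[
\Big|\ir Y_k''\re(\bar u\,\partial_ku)\,dx\Big|\le\|f_kY_k''\|_2\|\partial_ku\|_2\le C_0\Lambda^{-1}\big(1+K(u)\big).
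\]
Since $Y_k'\ge0$, and $Y_k'=1$ on $\{n_k\ge L\}$, Lemma \ref{hyper} gives
\[
\ir Y_k'|u|^p\,dx\ge\|u\|_p^p-CL^{\frac{p-2}2}K(u)^{\frac\beta2}.
\]
We sum over $k$ and use $N(p-2)=2\gamma$. The proof for $\bX[u]$ is the same.
\end{proof}

The next lemma shows that the motion of the field can be ignored. Its proof does not require the field to be differentiable in time.

\begin{lemma}\label{moving}
Let $g:S_\rho\to\R$ be continuous, and let $B>0$. Assume that
\[
G(\bY[u],u)\le g(u)\quad\text{and}\quad\|\bY[u]\|_\infty\le B\qquad\text{for all }u\in S_\rho .
\]
Then, for every solution of $(C_\rho)$, every $\phi\in C^1_c(T_-,T_+)$ and every $\eps>0$,
\begin{equation}\label{mov}
\int\phi^2\big[g(\psi)+\eps K(\psi)\big]\,dt\ge-\frac{B^2\rho^2}\eps\int(\phi')^2\,dt .
\end{equation}
If $V\in L^\infty$, the same holds with $\bX$ in place of $\bY$.
\end{lemma}

\begin{proof}
Write $\bY^t=\bY[\psi(t)]$ and $\cM(t)=\cM(\bY^t,\psi(t))$. Fix a compact interval $J\subset(T_-,T_+)$. By property (b), $[\bY^t]$ is bounded on $J$. The maps $\psi:J\to H^1$ and $g\circ\psi$ are uniformly continuous. Hence there is a nondecreasing function $\omega$, with $\omega(0^+)=0$, such that
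\begin{equation}\label{omega}
G(\bY^{t'},\psi(t))\le g(\psi(t))+\omega(|t-t'|)\qquad\text{for all }t,t'\in J .
\end{equation}

Let $t_1<t_2$ belong to $J$. By \eqref{cont}, property (d) applies to $n_k(t_2)$ and $n_k(t_1)$. Summing over $k$, we get
\[
\int_{t_1}^{t_2}\big[\cM(\bY^{t_2},\psi(t))-\cM(\bY^{t_1},\psi(t))\big]\,dt\le0 .
\]
So there exists $\bar t\in[t_1,t_2]$ such that $\cM(\bY^{t_2},\psi(\bar t))\le\cM(\bY^{t_1},\psi(\bar t))$. We apply \eqref{vir} to the fixed field $\bY^{t_1}$ on $[t_1,\bar t]$, and to the fixed field $\bY^{t_2}$ on $[\bar t,t_2]$. Together with \eqref{omega}, this gives
\begin{align*}
\cM(t_2)-\cM(t_1)&\le\int_{t_1}^{\bar t}G(\bY^{t_1},\psi(t))\,dt+\int_{\bar t}^{t_2}G(\bY^{t_2},\psi(t))\,dt\\
&\le\int_{t_1}^{t_2}g(\psi(t))\,dt+(t_2-t_1)\,\omega(t_2-t_1).
\end{align*}
We sum this inequality over a partition of any subinterval of $J$, and let the mesh tend to zero. It follows that $t\mapsto\cM(t)-\int_0^tg(\psi)$ is nonincreasing on $(T_-,T_+)$. Thus $\cM'\le g(\psi)$ in the sense of distributions. Since $|\cM(t)|\le B\rho\,K(\psi(t))^{1/2}$, we conclude that
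\[
\int\phi^2g(\psi)\,dt\ge-2\int\phi\phi'\cM\,dt\ge-\eps\int\phi^2K(\psi)\,dt-\frac{B^2\rho^2}\eps\int(\phi')^2\,dt .\qedhere
\]
\end{proof}

\subsection{The blow-up criterion}

\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{pinned}(a), the field $\bY=\bY[u]$ coincides with $x$ for $|x|\le R$. It also satisfies $|\bY-x|\le|x|$ and $0\le\dv\bY\le N$ everywhere. Since $R\ge1$, the H\"older and Sobolev inequalities give
\begin{align*}
|\Pi(\bY,u)-\Pi(x,u)|&\le\int_{|x|>R}|W|\,|u|\big(N|u|+2|\nabla u|\big)\,dx\\
&\le C\|W\|_{L^s(|x|>R)}\big(1+K(u)\big),
\end{align*}
with $C=C(N,s,\rho)$. Given $\eps>0$, we take $R$ and $\Lambda$ large and $L$ small. Since $\beta\le2$, Lemma \ref{Gest} yields
\[
G(\bY[u],u)\le2P(u)+\eps\big(1+K(u)\big)\qquad\text{for all }u\in S_\rho .
\]
By Proposition \ref{pinned}(b), $\|\bY[u]\|_\infty$ is bounded on $S_\rho$. Hence \eqref{main} follows from Lemma \ref{moving}.

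To prove the last statement, we use the identity
\begin{equation}\label{PF}
K(u)-\frac\gamma p\|u\|_p^p=\gamma F(u)-\frac{\gamma-2}2K(u)+\frac\gamma2\ir V|u|^2\,dx .
\end{equation}
Together with \eqref{form} and its analogue for $W$, it gives
\[
\frac{\gamma-2}4K(u)\le\gamma F(u)+C-P(u)\qquad\text{on }S_\rho .
\]
Hence, if $F(u)\le E$ and $P(u)\le-\delta$, then $1+K(u)\le-C_1P(u)$, where $C_1=C_1(N,p,V,\rho,E,\delta)$. We choose $\eps=1/(2C_1)$ in \eqref{main}, and we obtain
\[
\frac\delta2\int\phi^2\,dt\le C\int(\phi')^2\,dt
\]
for every $\phi\in C^1_c$ supported in the interior of $I$. This forces $|I|\le\pi\sqrt{2C/\delta}$.
\end{proof}

\subsection{Bounds for the kinetic energy}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Step 1. Global solutions}

Take $R=1+\rho^2$. Then choose $\Lambda$ large and $L$ small, so that the second line of \eqref{G} is at most $\frac{\gamma-2}8(1+K(u))$. With these parameters, $|\bY[u](x)|\le C\min\{1,|x|\}$. Hence \eqref{form} gives
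\[
|\Pi(\bY[u],u)|+\gamma\ir|V||u|^2\,dx\le\frac{\gamma-2}8K(u)+C .
\]
By \eqref{G} and \eqref{PF},
\[
G(\bY[u],u)\le2\gamma F(u)-\frac34(\gamma-2)K(u)+C .
\]
Lemma \ref{moving}, with $\eps=\frac{\gamma-2}4$, and the conservation of energy yield
\[
\frac{\gamma-2}2\int\phi^2K(\psi)\,dt\le\big(2\gamma F(\psi_0)+C\big)\int\phi^2\,dt+C\int(\phi')^2\,dt .
\]
Let $T_+=\infty$. Dilating a fixed $\phi\in C^1_c(0,\infty)$, we find $2\gamma F(\psi_0)+C\ge0$. Taking $\phi=1$ on $[t,t+1]$, with support in $(t-1,t+2)$, we obtain the second bound in (1).

\medskip
\emph{Step 2. The blow-up rate}

Now $V$ is bounded and $\beta<2$. We use the field $\bX[u]$, with $\Lambda$ large and fixed, and with a parameter $L\ge1$. The constants below do not depend on $L$. By Proposition \ref{field},
\[
\|\bX[u]\|_\infty\le C/L,\qquad|\Pi(\bX[u],u)|\le C\big(1+K(u)^{1/2}\big).
\]
Since $\frac{p-2}{2-\beta}=\frac2\alpha$, Young's inequality gives $L^{\frac{p-2}2}K^{\frac\beta2}\le\eps K+C_\eps L^{2/\alpha}$. Arguing as in Step 1, we arrive at
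\[
\int\phi^2K(\psi)\,dt\le CL^{2/\alpha}\int\phi^2\,dt+CL^{-2}\int(\phi')^2\,dt,
\]
where $C$ also depends on $F(\psi_0)$. For small $\sigma>0$, we take $\phi=1$ on $[T_+-2\sigma,T_+-\sigma]$, with support in $[T_+-3\sigma,T_+-\sigma/2]$ and $|\phi'|\le C_0/\sigma$. The choice $L=\sigma^{-\alpha/(1+\alpha)}$ gives
\[
\int_{T_+-2\sigma}^{T_+-\sigma}(T_+-t')K(\psi(t'))\,dt'\le C\sigma^{\frac{2\alpha}{1+\alpha}} .
\]
Summing over $\sigma=2^{-j}(T_+-t)$, $j\ge1$, we obtain (2).
\end{proof}

\section{Proof of Theorem \ref{T1}}

It remains to show that $P$ is bounded away from zero along the solutions that start in $\cB$. This part follows the classical scheme of Berestycki and Cazenave \cite{BC}.

Let $F_\infty$ and $P_\infty$ denote $F$ and $P$ for $V\equiv0$. We set
\[
A=K(Z_\rho),\qquad\tau(u)=\big(K(u)/A\big)^{1/2},\qquad u_h(x)=h^{N/2}u(hx).
\]
Then $u_h\in S_\rho$ and $\tau(u_h)=h\,\tau(u)$. The function $Z_\rho$ is optimal in the Gagliardo--Nirenberg inequality \cite{We}, and $P_\infty(Z_\rho)=0$. Hence $m_\rho=(\frac12-\frac1\gamma)A$, and on $S_\rho$ we have
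\begin{equation}\label{GN}
F_\infty\ge A\Big(\frac{\tau^2}2-\frac{\tau^\gamma}\gamma\Big),\qquad P_\infty\ge A(\tau^2-\tau^\gamma).
\end{equation}
For $k=0,1$,
\[
h\frac d{dh}\ir V_k|u_h|^2\,dx=-\ir V_{k+1}|u_h|^2\,dx,\qquad\Pi(x,u)=-\ir V_1|u|^2\,dx .
\]
These identities are clear for $u\in C_c^\infty$, and they extend to $H^1$ by \eqref{small}. In particular, $h\frac d{dh}F(u_h)=P(u_h)$. We introduce
\[
H(u)=F(u)-\frac1\gamma P(u)=m_\rho\tau(u)^2-\ir\Big(\frac{V_0}2+\frac{V_1}{2\gamma}\Big)|u|^2\,dx .
\]
In what follows $\eta$ is small, depending only on $\gamma$.

\medskip
\emph{Step 1. The energy along dilations}

By \eqref{small} and \eqref{GN}, on $S_\rho$ we have
\begin{equation}\label{est}
P>0\ \text{ where }\tau=\tfrac12,\qquad|H-m_\rho\tau^2|\le\eta A(1+\tau^2).
\end{equation}
Moreover, if $\tau=\tau(u_h)\ge\frac12$, then
\begin{equation}\label{Hinc}
h\frac d{dh}H(u_h)\ge2m_\rho\tau^2-\eta A(1+\tau^2)>0 .
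\end{equation}
The definition of $H$ gives
\[
\frac d{dh}\big(h^{-\gamma}P(u_h)\big)=-\gamma h^{-\gamma}\frac d{dh}H(u_h).
\]
So $h^{-\gamma}P(u_h)$ is strictly decreasing in the range $\tau(u_h)\ge\frac12$. Both $P(u_h)$ and $F(u_h)$ tend to $-\infty$ as $h\to\infty$. Therefore $P(u_h)$ has exactly one zero $h(u)$ in this range, and $h(u)$ maximizes $F(u_h)$ there.

We claim that $h(u)$ maximizes $F(u_h)$ over all $h>0$. Let $\tau(u_h)\le\frac12$ and $\tau(u_{h'})=1$. By \eqref{GN},
\[
F_\infty(u_{h'})-F_\infty(u_h)\ge A\int_{1/2}^1(\tau-\tau^{\gamma-1})\,d\tau>2\eta A .
\]
Since $|F-F_\infty|\le\eta A$ where $\tau\le1$, we get $F(u_{h'})>F(u_h)$, and the claim follows. The path $h\mapsto u_h$ belongs to $\Gamma$, and every path in $\Gamma$ meets $\{\tau=1\}$. Hence
\begin{equation}\label{level}
m_\rho-\eta A\le m_{V,\rho}\le F(u_{h(u)})=H(u_{h(u)})\qquad\text{for all }u\in S_\rho .
\end{equation}

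\medskip
\emph{Step 2. The dichotomy}

Let $\tau(u)\ge\frac12$ and $P(u)\le0$. Then $h(u)\le1$, so \eqref{Hinc} and \eqref{level} give $m_{V,\rho}\le H(u)$. This means that
\begin{equation}\label{key}
P(u)\le-\gamma\big(m_{V,\rho}-F(u)\big).
\end{equation}
By \eqref{est} and \eqref{key}, the set $\cB$ is both open and closed in $\{u\in S_\rho:F(u)<m_{V,\rho}\}$. By the conservation laws, $\cB$ and its complement in this set are invariant under the flow.

If $\psi_0\in\cB$, then \eqref{key} gives $P(\psi(t))\le-\gamma(m_{V,\rho}-F(\psi_0))$ on $(T_-,T_+)$. Statement (1) now follows from Theorem \ref{T2}, with $E=m_{V,\rho}$.

If $\psi_0\notin\cB$, then at each time either $\tau(\psi(t))\le\frac12$ or $P(\psi(t))\ge0$. In the second case $H(\psi(t))\le F(\psi_0)$. By \eqref{est}, $\tau(\psi(t))$ is bounded, and statement (2) follows from the blow-up alternative.
\qed

\begin{proof}[Proof of Corollary \ref{C1}]
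For $V\equiv0$ we have $m_{V,\rho}=m_\rho$, by \eqref{level} with $u=Z_\rho$ and $\eta=0$. If $F(\psi_0)<m_\rho$ and $\tau(\psi_0)>1$, then
\[
P(\psi_0)=\gamma\big(F(\psi_0)-m_\rho\tau(\psi_0)^2\big)<0,
\]
so $\psi_0\in\cB$. If $F(\psi_0)\le0$, then $\tau(\psi_0)>1$ by \eqref{GN}.
\end{proof}

\begin{rem}\label{sharp}
In \cite{MRV} the paths are real valued and join $(Z_\rho)_{h_0}$ to $(Z_\rho)_{h_1}$. Under \eqref{small}, for $h_0$ small and $h_1$ large, this gives the same level $m_{V,\rho}$. Indeed, such a path extends by dilations to an element of $\Gamma$. Conversely, given $\xi\in\Gamma$, one truncates $|\xi|$ at two points $u$, one with small gradient and one with very negative energy. Each of them is joined to a dilation of $Z_\rho$ by first dilating $u$, and then following a strongly dilated copy of a fixed path from $u$ to $Z_\rho$. By Step 1, the added arcs lie below $m_\rho-\eta A$.

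Let now $v$ be a normalized solution with $F(v)=m_{V,\rho}$. Then $P(v)=0$, and $\tau(v)>\frac12$ by \eqref{est} and \eqref{level}. Hence $v_h\in\cB$ for every $h>1$. So the profile of this standing wave lies on the boundary of $\cB$, and the level in Theorem \ref{T1} cannot be raised.
\end{rem}

\end{document}
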